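# Quotient Spaces Modulo Arbitrary Group Schemes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Groups that vary with parameters are often not flat. The automorphism group of a variety, or the centralizer of a matrix, can acquire extra components or extra dimensions at special parameter values. The standard existence theorems for geometric quotients exclude such groups, and they also require some form of properness of the action. This article drops both assumptions and gives necessary and sufficient conditions for a quotient to exist. The answer is complete in positive characteristic. In mixed characteristic it decides when a quotient extends from characteristic zero.

Fix an excellent scheme $S$. A *space* is a separated algebraic space of finite type over $S$. Let $G$ be any separated group scheme of finite type over $S$, acting on a space $X$.

**1.1 Problem.** A *quotient* of $X$ is a $G$-invariant, universally submersive morphism of spaces $q:X\to Z$ whose geometric fibers are the orbits. When does a quotient exist?

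This is a topological quotient in the sense of [Kollár97, 2.7.2], required to be separated and of finite type. It always produces a geometric quotient $X/G$, universally homeomorphic to $Z$, which is of finite type if $X$ is reduced (2.1).

**1.2 Earlier work.** [Kollár97, 1.1] conjectures that proper actions have quotients, with the proviso that $G$ be flat or at least universally open. Building on [Seshadri72], Theorem 1.5 of that paper proves this for reductive $G$, and for affine $G$ over a field of positive characteristic. [Keel-Mori97] proves it for every flat $G$ acting properly with finite stabilizers. [Rydh13] removes the Noetherian hypotheses, and [AHH23] treats non-proper actions through good moduli spaces. All these theorems concern flat groups or groupoids.

Without flatness, the closest results concern finite equivalence relations. These have quotients in characteristic $p$ [Kollár12, Thm. 6]. In mixed characteristic they have quotients as soon as they do over $\mathbb Q$ [Witaszek22, Thm. 1.4].

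Three conditions enter the general answer.

**1.3 Definition.** (1.3.1) The action is *closed* if the image $R$ of $G\times X\to X\times X$ is closed.

(1.3.2) It has *closed saturations* if $G\cdot\overline{Gx}$ is closed in $X_T$ for every Noetherian $S$-scheme $T$ and every point $x\in X_T$.

(1.3.3) It is *rigid* if, roughly speaking, no complete positive dimensional family of general orbits collapses to a single special orbit. This is tested over discrete valuation rings, and formal families are allowed. The precise definition is (4.3).

Proper actions are closed. Condition (1.3.2) holds whenever $G$ is universally open or finite over $S$.

**1.4 Theorem.** *For an arbitrary action of $G$ on $X$, the following are equivalent.*

*(1.4.1) $X$ has a quotient.*

*(1.4.2) The action has closed saturations, $X_{\mathbb Q}$ has a quotient over $S_{\mathbb Q}$, and $X_V$ has a quotient for every complete DVR $V$ over $S$.*

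*(1.4.3) The action is closed, has closed saturations and is rigid, and $X_{\mathbb Q}$ has a quotient over $S_{\mathbb Q}$.*

In positive characteristic the condition on $X_{\mathbb Q}$ is empty. In many cases rigidity can be omitted too.

**1.5 Theorem.** *Assume that $X_{\mathbb Q}$ has a quotient and that one of the following holds.*

*(1.5.1) The dimension of the fibers of $G$, or the dimension of the orbits, is locally constant.*

*(1.5.2) The action is proper, and the geometric fibers of $G$ are affine with solvable reduced identity component.*

*Then $X$ has a quotient iff the action is closed and has closed saturations.*

**1.6 Corollary.** *Assume that $G$ has affine fibers and is flat over $S_{\mathbb Q}$.*

*(1.6.1) If $G=E\cdot H$, where $H\subset G$ is a universally open subgroup scheme and $E\subset G$ is finite over $S$, then every proper action of $G$ has a quotient.*

*(1.6.2) If $G$ is a closed subgroup scheme of $GL_{n,S}$, then every proper action of $G$ has a quotient iff the translation action on $GL_{n,S}$ has one.*

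When the orbit dimension jumps, the quotient has to be built by contracting subvarieties. The main step is a contraction criterion with no positivity assumption.

**1.7 Theorem.** *Let $T\subset S$ be a Cartier divisor whose points have characteristic $p>0$. Let $Y$ be a space and $f:\operatorname{red}Y_T\to W$ a proper morphism of $T$-spaces. Then $f$ extends, up to a finite universal homeomorphism of $W$, to a proper morphism $Y\to Z$ which is an isomorphism over $S\setminus T$ iff no positive dimensional part of a fiber of $f$ deforms formally out of $Y_T$, in the sense of (5.1.3).*

**1.8 Comments.** (1.8.1) Neither closed saturations nor rigidity can be omitted from (1.4.3), even for free and proper actions; see (7.1) and (7.2).

(1.8.2) I give no criterion in characteristic zero. There the three conditions of (1.3) do not suffice, even for a free action of a finite reduced group scheme with $S$ and $X$ smooth (7.3). If $G$ is flat over $S_{\mathbb Q}$ and acts properly with finite stabilizers, then $X_{\mathbb Q}$ has a quotient by [Keel-Mori97].

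(1.8.3) The contraction theorems of [Keel99], [Cascini-Tanaka20] and [Witaszek22] start with a nef line bundle on the total space. In (1.7) no line bundle is given, and $Y$ need not be a scheme.

**1.9 Plan of the proof.** Section 2 introduces families of orbits, which serve as maps to the quotient before it is known to exist. Section 3 constructs families that are proper over the quotient. Rigidity is defined in section 4, and (1.7) is proved in section 5. Section 6 assembles the quotient by Noetherian induction on $S$. Section 7 contains the examples.

**1.10 Conventions.** Products are over the base, and closed subsets carry the reduced structure unless stated otherwise. We freely use Nagata compactification [CLO12], flattening by blow-ups [Raynaud-Gruson71, I.5.7.9], and Chow's lemma, formal functions and the Grothendieck existence theorem [Knutson71].

A finite type morphism of Noetherian algebraic spaces is universally submersive iff every map from a DVR to its target lifts after an extension. In that case the same holds for all valuation rings [Rydh10, §2].

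## 2. Quotients and Families of Orbits

This section shows that, away from characteristic zero, it is enough to construct a quotient up to universal homeomorphism.

**2.1 Proposition.** *Let $q:X\to Z$ be a quotient. Then $X/G:=\operatorname{Spec}_Z(q_*\mathcal O_X)^G$ is a geometric quotient, and $X/G\to Z$ is a universal homeomorphism. The latter is finite if $X$ is reduced.*

*Proof.* Let $Z'$ be the spectrum of a finitely generated subalgebra of $(q_*\mathcal O_X)^G$. The image of $X\to Z'$ is dense. Its preimage under the submersive map $X\times_ZZ'\to Z'$ is the graph of $X\to Z'$, since the fibers of $q$ are orbits. So the image is closed, and $X\to Z'$ is onto. Hence $Z'\to Z$ is bijective on geometric points and universally submersive, so it is a finite universal homeomorphism. Passing to the limit gives the first two assertions.

If $X$ is reduced, then locally $(q_*\mathcal O_X)^G$ lies in the integral closure of $\mathcal O_Z$ in the product of the function fields of $X$. That closure is finite by excellence. ∎

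The next lemma is a variant of the push-out results [Kollár97, 8.4–8.9] and [Witaszek22, Thm. 1.6], and uses the same $p$-th power argument. We often apply it with the trivial group.

**2.2 Lemma.** *Let $p$ be a prime and $U\subset S$ an open set containing $S[1/p]$. Let $\gamma:\Gamma\to X$ be a finite universal homeomorphism, and $f:\Gamma\to Z$ a morphism of spaces that is constant on geometric orbits. Assume that, over $U$, $\gamma$ is an isomorphism and $f$ is $G$-invariant.*

*Then there is a finite universal homeomorphism of spaces $Z\to Z'$, an isomorphism over $U$, such that $\Gamma\to Z'$ factors through a $G$-invariant morphism $X\to Z'$.*

*Proof.* We use two facts.

(2.2.1) If $a-a'$ is nilpotent and killed by a power of $p$, then $a^{p^r}=a'^{\,p^r}$ for $r\gg0$. This follows from the binomial formula.

(2.2.2) Every function $a$ on $\Gamma$ has a $p^r$-th power that comes from $X$. Locally, some $p^r$-th power of $a$ has the form $b+pc$ with $b$ coming from $X$ [Kollár97, 6.6]. We have $(b+pc)^{p^e}\equiv b^{p^e}$ modulo $p^e$, and $p^e$ kills the cokernel of $\mathcal O_X\to\gamma_*\mathcal O_\Gamma$ for $e\gg0$. By (2.2.1) the local lifts glue after a further power.

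An étale $Z_1\to Z$ pulls back to an étale space over $\Gamma$, which comes from a unique étale $X_1\to X$. The action lifts to $X_1$. Indeed, the two pull-backs of $X_1$ to $G\times X$ are canonically isomorphic over $\operatorname{red}(\Gamma\times_X(G\times X)\times_X\Gamma)$, where the two maps to $Z$ agree, and finite universal homeomorphisms preserve étale sites.

For $Z_1=\operatorname{Spec}A$ lying over an affine open subset of $S$, set
$$C=\{(a,b)\in A\times H^0(X_1,\mathcal O)^G:\ f^*a=\gamma^*b\}.$$
The map $C\to A$ has nilpotent kernel and is an isomorphism over $U$. Every $a\in A$ has a $p^r$-th power in its image: apply (2.2.2) on $X_1$ and then (2.2.1) on $G\times X_1$. Thus $\operatorname{Spec}A\to\operatorname{Spec}C$ is a finite universal homeomorphism.

An étale $A$-algebra $A'$ therefore comes from an étale $C$-algebra. By flat base change, this is the ring that our construction attaches to $A'$. So the schemes $\operatorname{Spec}C$ glue to a quasi-compact, quasi-separated algebraic space $Z_\infty$. It has all the required properties, except that it need not be of finite type.

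By [Rydh15, Thm. D], $Z_\infty$ is affine over an algebraic space $Z_0$ of finite presentation over $S$. On finitely many charts of $Z_0$ choose algebra generators $a_j$ of $\mathcal O_Z$. Take a finitely generated subalgebra $\mathcal O_{Z'}\subset\mathcal O_{Z_\infty}$ so large that

- the $a_j$ are integral over it,
- the elements $a_j\otimes1-1\otimes a_j$ are nilpotent in $\mathcal O_Z\otimes_{\mathcal O_{Z'}}\mathcal O_Z$, and
- it equals $\mathcal O_Z$ over $U$.

Then $Z\to Z'$ is a finite universal homeomorphism, and $Z'$ is separated because $Z$ is. ∎

**2.3 Definition.** A *family of orbits* over a space $Y$ is a closed subset $D\subset Y\times X$ such that $D\to Y$ is universally submersive and each geometric fiber $D_y$ is one orbit. The family is *complete*, *finite* or *full* if $D\to X$ is proper, finite or surjective, respectively.

The graph of a quotient is a complete family in which every orbit occurs exactly once.

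**2.4 Lemma.** *(2.4.1) Families pull back along any morphism $Y'\to Y$. Completeness is preserved if $Y'\to Y$ is proper.*

*(2.4.2) Let $Y'\to Y$ be proper and surjective. A complete family over $Y'$ that is constant on the geometric fibers descends to a complete family over $Y$.*

*(2.4.3) For families $D_i$ over $Y_i$, the matching locus*
$$E=\{(y_1,y_2):(D_1)_{y_1}=(D_2)_{y_2}\}\subset Y_1\times Y_2$$
*is closed. If $D_2$ is complete, then $E\to Y_1$ is proper.*

*Proof.* The first part is clear. For the second, take the image of the family in $Y\times X$.

For the third, base change by $D_1\to Y_1$ turns $E$ into $D_1\times_XD_2$. This is closed in $D_1\times Y_2$, and it is proper over $D_1$ if $D_2$ is complete. Closedness and universal closedness descend along universally submersive morphisms. ∎

**2.5 Lemma.** *Let $U\supset S[1/p]$ be open. Let $D$ be a complete family over $Z$ in which every orbit occurs exactly once. If $D_U$ is the graph of a quotient $X_U\to Z_U$, then $X$ has a quotient.*

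*Proof.* Give $D$ a scheme structure that restricts to the graph over $U$. The map $D\to X$ is proper and bijective on geometric points, so it is a finite universal homeomorphism. Apply (2.2) to $X\leftarrow D\to Z$. ∎

## 3. Complete Families

In this section the action is closed and has closed saturations. By étale descent, (1.3.2) then also holds when $T$ is a Noetherian algebraic space.

**3.1 Proposition.** *There is a full and complete family of orbits.*

*Proof.* Let $x$ be a generic point of $X$. Let $\bar P$ be an integral proper $S$-scheme with function field $K=k(x)$, and $O\subset X_K$ the orbit of $x$. After blowing up $\bar P$, we may assume that the closure $C\subset X_{\bar P}$ of $O$ is flat over $\bar P$. Its image $P\subset\bar P$ is open.

By flatness $O\times_KO$ is dense in $C\times_PC$. Hence $C\times_PC$ maps into the closed set $R$, so each geometric fiber of $C\to P$ lies in one orbit.

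By (1.3.2), $D:=G\cdot C$ is closed in $X_{\bar P}$. It lies over $P$, and $D\to P$ is universally submersive because $C\to P$ is. So $D$ is a complete family. Its image in $X$ is closed and contains $x$. Take the disjoint union over all $x$. ∎

For orbits of constant dimension we can make the family finite. First we need enough slices.

**3.2 Lemma.** *Assume that all orbits have dimension $d$. There is a separated scheme $L$ of finite type and a morphism $L\to X$ with the following properties.*

*(3.2.1) Each geometric orbit has finite preimage in $L$.*

*(3.2.2) Let $V$ be a DVR and $a\in X(V)$. After an extension of $V$, there is $b\in L(V)$ whose generic point lies in the orbit of the generic point of $a$.*

*Proof.* Let $X'\to X$ be an affine étale cover, and $E\subset X'\times X'$ the preimage of $R$. The fibers $E_x$ have pure dimension $d$. For a $d$-tuple $\phi$ of functions on $X'$, let $L_\phi$ be the set of $y\in\phi^{-1}(0)$ that are isolated in $E_y\cap\phi^{-1}(0)$. It is open in $\phi^{-1}(0)$ and satisfies (3.2.1).

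Let $O'$ be a geometric irreducible component of some $E_x$. Choose $\phi$ such that $O'\to\mathbb A^d$ is dominant. It is quasi-finite on a dense open subset of $O'$ that misses the other components. The image of this subset contains a point whose coordinates are roots of monic polynomials $h_j\in\mathbb Z[z]$, since such points are dense. After replacing each $\phi_j$ by $h_j(\phi_j)$, the set $L_\phi$ meets $O'$.

So finitely many $L_\phi$ meet all geometric components of $E_x$. These components, and the chosen points on them, spread out over a generically finite cover of $\overline{\{x\}}$ [EGA, IV.9.7.7]. Hence the same $L_\phi$ work on a dense open subset of $\overline{\{x\}}$. By Noetherian induction, a finite disjoint union $L$ of sets $L_\phi$ meets every geometric component of every $E_x$.

For (3.2.2), extend $V$ and lift $a$ to $X'$. In $X'_V$ take the closure of the generic orbit of $a$, and let $C$ be an irreducible component of it containing $a$. The special fiber $C_0$ has pure dimension $d$. It lies in $E_{a(0)}$ because $E$ is closed. So some closed point $z\in C_0$ lies on some $L_\phi$.

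Now $\dim\mathcal O_{C,z}=d+1$, while $z$ is isolated in $C_0\cap\phi^{-1}(0)$. Hence $C\cap\phi^{-1}(0)$ has a component through $z$ that dominates $\operatorname{Spec}V$. A DVR dominating this component at $z$ gives $b$. ∎

The gluing in the next proof is the one used in [Seshadri72, Thm. 6.1].

**3.3 Proposition.** *If the orbit dimension is locally constant, there is a full and finite family of orbits.*

*Proof.* We may assume that the dimension is constant, and take $L$ as in (3.2). Fix a generic point $x$ of $X$ and a point $x_0\in L$ that maps into $Gx$. Let $K$ be a finite extension of $k(x_0)$ over which all geometric points $x_0,\dots,x_n$ of $L$ in the orbit of $x_0$ are rational. By (3.2.1), $K$ is finite over the residue field of the image of each $x_i$. Let $P_i$ be the normalization in $K$ of the closure of that image.

Let $P_{ij}\subset P_i\times P_j$ be the closure of $\operatorname{Spec}K$. It maps into $R$, so both projections are quasi-finite and birational. By Zariski's main theorem they are open immersions. Thus the $P_i$ glue along the $P_{ij}$ to a separated scheme $P$. The maps $P_i\to X$ define a family $D$ over $P$, and $D\to X$ is quasi-finite.

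Let $\bar P$ be a compactification of $P$, and $C\subset X_{\bar P}$ the closure of the generic orbit $O$. Any point of $C\setminus O$ is the center of a DVR $V\to X_{\bar P}$ with generic point in $O$. By (3.2.2), after an extension, one of the $x_i$ extends to a $V$-point of $L$, and hence of $P_i$. So $V\to\bar P$ lands in $P$.

Therefore $C$ lies over $P$, and $D=G\cdot C$. By (1.3.2) this is closed in $X_{\bar P}$, so $D\to X$ is finite. Take the disjoint union over all $x$. ∎

**3.4 Corollary.** *Assume that $\dim G_s$ is locally constant on $S$. Then the orbit dimension is locally constant. If moreover a prime $p$ is nilpotent on $S$, then $X$ has a quotient.*

*Proof.* Since $R$ is closed, the orbit dimension is upper semicontinuous. So is the dimension of the stabilizer, and their sum is $\dim G_s$. Hence both are locally constant.

Let $P$ carry a full and finite family. By (2.4.3) the matching locus in $P\times P$ is a finite set theoretic equivalence relation. By [Kollár12, Thm. 6], its classes are the geometric fibers of a finite surjection of spaces $\operatorname{red}P\to Z$. The family descends to $Z$, and (2.5) applies with $U=\emptyset$. ∎

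Next we extend a quotient from an open subset of $S$ to a complete family, without modifying it over that subset. Flattening does not apply directly, so we need a substitute. Its proof uses limits of blow-ups as in [Temkin11].

**3.5 Lemma.** *Let $\Gamma\to B$ be a morphism of spaces, $B^\circ\subset B$ an open subspace and $\Gamma^\circ$ its preimage. For a blow-up $B'\to B$ with center outside $B^\circ$, let $\Gamma'\subset\Gamma\times_BB'$ be the scheme theoretic closure of $\Gamma^\circ$. One can choose $B'$ such that the image of*
$$\Gamma'\times_{B'}\Gamma'\to\Gamma\times_B\Gamma$$
*lies in the closure of $\Gamma^\circ\times_B\Gamma^\circ$.*

*Proof.* Call such blow-ups admissible. The desired property persists under further admissible blow-ups. An admissible blow-up of an étale chart of $B$ is dominated by the pull-back of one of $B$, as one sees by flattening it over $B$. So we may assume that $B$ and $\Gamma$ are affine and that $B^\circ=(t\ne0)$ for a nonzero divisor $t$.

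Suppose that every $\Gamma'\times_{B'}\Gamma'$ has points that violate the assertion. These sets of points are compact in the constructible topology, so there is a compatible system of them. Let $b'\in B'$ be their images, and set
$$O=\varinjlim\mathcal O_{B',b'},\qquad M=\varinjlim\,\mathcal O(\Gamma'\times_{B'}\operatorname{Spec}\mathcal O_{B',b'}).$$
The system defines a prime of $M\otimes_OM$. It suffices to show that $t$ is a nonzero divisor on this ring. The prime is then a specialization of a point where $t\ne0$, which is a contradiction.

The element $t$ is a nonzero divisor on $O$ and on $M$. Every finitely generated ideal of $O$ containing $t$ is principal, since it can be blown up. If $a$ is its generator, then $a$ divides $t$, so
$$\operatorname{Tor}_1^{O/t}(M/t,O/a)=\operatorname{Tor}_1^O(M,O/a)=0.$$
Thus $M/t$ is flat over $O/t$. Hence $\operatorname{Tor}_1^O(M,M/t)=0$, and $t$ is injective on $M\otimes_OM$. ∎

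**3.6 Proposition.** *Let $U\subset S$ be open and $X_U\to Z_U$ a quotient. There is a space $Y$ with $Y_U=Z_U$, carrying a complete family that extends the graph of the quotient.*

*Proof.* Let $P$ carry a full and complete family. Choose compactifications $P\subset\bar P$ and $Z_U\subset\bar Y$ over $S$, with $Z_U$ dense. The matching locus $\Gamma^\circ\subset P_U\times Z_U$ is proper and surjective over $Z_U$. Let $\bar\Gamma\subset\bar P\times\bar Y$ be its closure.

Let $E\subset P\times P$ be the matching locus. By (3.5), after blowing up $\bar Y$ outside $Z_U$, any two geometric points of one fiber of $\bar\Gamma\to\bar Y$ give a pair $(p_1,p_2)$ in the closure of $E$ in $\bar P\times\bar P$. Since $E\to P$ is proper, $E$ is closed in $P\times\bar P$. So if $p_1\in P$, then $p_2\in P$, and the two points define the same orbit.

It follows that $\Gamma:=\bar\Gamma\cap(P\times\bar Y)$ is the full preimage of an open subspace $Y\subset\bar Y$. As $\Gamma\to P$ is proper, the pulled back family on $\Gamma$ is complete. It descends to $Y$ by (2.4.2).

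Finally, the matching locus in $Y_U\times Z_U$ is proper over $Y_U$ and contains the closed graph of $Z_U\hookrightarrow Y_U$. So $Z_U$ is closed and dense in $Y_U$, hence equal to it. ∎

## 4. Rigidity

Morphisms of spaces satisfy a formal version of the rigidity lemma. We require the same of families of orbits.

**4.1 Definition.** A *test space* is a Noetherian formal algebraic space $\mathfrak A$ such that

- an ideal of definition is generated by a global nonzero divisor $t$, and
- the underlying reduced space $A$ is connected and proper over some field.

Then $K=H^0(A,\mathcal O_A)$ is a field. It need not lift to $\mathfrak A$. A morphism or a family is *constant on $A$* if it takes one value on $A(\bar K)$. Since $A$ is geometrically connected, a morphism to a space that takes finitely many values on $A(\bar K)$ is constant on $A$.

**4.2 Lemma.** *(4.2.1) Let $\mathfrak A\to Y$ be a morphism from a test space, and $E\to Y$ a proper surjection. There are finitely many normal test spaces $\mathfrak B_j$, finite over $\mathfrak A\times_YE$, such that $\coprod B_j\to A$ is onto.*

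*(4.2.2) If $\mathfrak B$ is a normal test space, then $\Lambda=H^0(\mathfrak B,\mathcal O)$ is a complete DVR, over which $\mathfrak B$ is flat and adic. Every morphism from $\mathfrak B$ to a space that is constant on $B$ factors through $\operatorname{Spec}\Lambda$.*

*Proof.* A Noetherian $I$-adically complete ring that is quasi-excellent modulo $I$ is quasi-excellent, by a theorem of Gabber [Kurano-Shimomoto21]. So the affine charts of $\mathfrak A\times_YE$ are quasi-excellent, and the maps between them are regular. Their normalizations are therefore finite and glue. Let the $\mathfrak B_j$ be the connected components of the normalization on which $t\ne0$. They cover $A$ because, for a chart $\operatorname{Spf}R$ of $\mathfrak A$, the closure of $(t\neq0)$ in $E\times_Y\operatorname{Spec}R$ maps onto $\operatorname{Spec}R$.

For (4.2.2), let $v_i$ be the valuations at the generic points of $B$. For $0\ne b\in\Lambda$ write
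$$\mu(b):=\min_i v_i(b)/v_i(t)=n/m.$$
By normality $b^m/t^n$ is regular. It restricts to a nonzero element of the field $H^0(B,\mathcal O_B)$, so it is a unit. Thus $b$ divides $b'$ iff $\mu(b)\le\mu(b')$, and $\Lambda$ is a DVR whose nonzero elements are nonzero divisors on $\mathfrak B$. It is $t$-adically complete.

If a morphism sends $B$ to a point $z$, it lifts to an affine étale neighborhood of $z$ with the same residue field. Hence it factors through $\operatorname{Spec}\Lambda$. ∎

**4.3 Definition.** Let $V$ be a complete DVR over $S$, and let $Y$ be a $V$-space with a family of orbits of $X_V$. The family is *rigid* if the following holds for every test space $\mathfrak A$, flat and adic over $V$, and every $V$-morphism $u:\mathfrak A\to Y$:

*if the family is constant on $A$, then $u$ is constant on $A$.*

The *action is rigid* if, for every $V$, every family in which each orbit of the generic fiber occurs only finitely often is rigid.

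Finite families are rigid, by the last remark in (4.1). The next lemma shows that it is enough to test one family over each $V$.

**4.4 Lemma.** *Assume that $X_V$ has a full, complete and rigid family, parametrized by $P$. Then every family in which each orbit of the generic fiber occurs only finitely often is rigid.*

*Proof.* Let $Y$ carry such a family, and take $u:\mathfrak A\to Y$ with the family constant on $A$. The matching locus $E\subset Y\times P$ is proper and surjective over $Y$. Its generic fiber is quasi-finite over $P$.

Take $\mathfrak B_j\to E$ as in (4.2.1). By rigidity $\mathfrak B_j\to P$ is constant on $B_j$, so it factors through the DVR $\Lambda$ of (4.2.2). The generic fiber of $E\times_P\operatorname{Spec}\Lambda$ is finite, so its closure is quasi-finite over $\Lambda$. Being flat, $\mathfrak B_j$ maps into this closure. Hence $u$ is constant on each $B_j$, and therefore on $A$. ∎

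## 5. Contractions

This section proves (1.7) and does not involve the group.

**5.1 Definition.** Let $T\subset S$ be a closed subscheme whose points have characteristic $p>0$, and set $U=S\setminus T$. For a space $Y$ write $Y_0=\operatorname{red}Y_T$. Let $f:Y_0\to W$ be a proper morphism to a space supported over $T$.

(5.1.1) A *contraction* of $(Y,f)$ consists of a proper morphism of spaces $g:Y\to Z$, an isomorphism over $U$, and a finite morphism $W\to Z$. The latter is required to be universally injective with image $Z_T$, and to be compatible with $f$ and $g$.

(5.1.2) $(Y,f)$ is *negative* if there is an ideal $I\subset\mathcal O_Y$, trivial over $U$, such that $\mathcal O(1)$ on $(\operatorname{Bl}_IY)_0$ is ample over $W$.

(5.1.3) Suppose that $T$ is a Cartier divisor. Consider morphisms $u:\mathfrak A\to Y$ from test spaces for which $t$ is the pull-back of an equation of $T$. We call $(Y,f)$ *rigid* if $u$ is constant on $A$ whenever $f\circ u$ is.

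In (5.1.2) we may multiply $I$ by the ideal of $T$, so that its zero set is all of $Y_T$. It follows that negativity depends only on a neighborhood of $Y_T$ in the reduced closure of $Y_U$. It is also unchanged if $f$ is composed with a finite morphism.

We use the following form of [Artin70, 3.1, 6.1, 6.2]. For algebraization over an excellent base, see [Stacks, Tag 0GIB].

**5.2 Theorem (Artin).** *Let $\Delta$ be an effective Cartier divisor on a space $Y$, and $h:\Delta\to B$ a proper morphism of spaces. Assume that $\mathcal O_\Delta(-\Delta)$ is $h$-ample and that $R^1h_*\mathcal O_\Delta(-m\Delta)=0$ for all $m\ge1$. Then $B$ is a closed subspace of a space $Z$, and $h$ extends to a proper morphism $g:Y\to Z$ inducing $Y\setminus\Delta\cong Z\setminus B$.*

Passing to a finite cover of $Z$, we may assume that
$$\mathcal O_Z=g_*\mathcal O_Y\times_{h_*\mathcal O_\Delta}\mathcal O_B.\tag{5.2.1}$$

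The next proof combines (5.2) with $p$-th powers, as in [Keel99, 1.6].

**5.3 Proposition.** *$(Y,f)$ has a contraction iff it is negative.*

*Proof.* Let $g:Y\to Z$ be a contraction. By [Raynaud-Gruson71, I.5.7.12], the blow-up of some ideal $\mathfrak c\subset\mathcal O_Z$, trivial over $U$, factors through $Y$. It is then also the blow-up of $I=\mathfrak c\mathcal O_Y$. So $(Y,f)$ is negative.

Conversely, take $I$ with zero set $Y_T$, and let $\Delta\subset Y'=\operatorname{Bl}_IY$ be the exceptional divisor. By (2.2), for each $r$ the map $Y'_0\to W$ extends to a proper morphism $h_r:r\Delta\to W_r$, where $W\to W_r$ is a finite universal homeomorphism.

The Stein factorization of $h_r|_\Delta$ does not depend on $r$. By Serre vanishing we can therefore choose $r$ such that $R^1h_{r*}\mathcal O_\Delta(-m\Delta)=0$ for all $m\ge r$. Then (5.2) applies to $r\Delta$ and gives $Y'\to Z$.

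The scheme theoretic image of $Y'\amalg Y_0$ in $Y\times Z$ maps to $Y$ by a finite universal homeomorphism, which is an isomorphism over $U$. Now (2.2) gives a contraction. ∎

**5.4 Theorem.** *Assume that $T$ is a Cartier divisor. Then $(Y,f)$ has a contraction iff it is rigid.*

*Proof of necessity.* Let $Y\to Z$ be a contraction and let $f\circ u$ be constant on $A$. By (4.2) we may assume that $\mathfrak A$ is normal and that $\mathfrak A\to Z$ factors through a DVR $\Lambda$. The generic fiber of $Y\times_Z\operatorname{Spec}\Lambda$ is a point, and $\mathfrak A$ maps into its closure. So $u$ is constant on $A$. ∎

Sufficiency occupies (5.5)–(5.8). We try to lift sections of an anti-ample sheaf to all orders. If this fails, their base locus turns out to be a formal subspace that violates rigidity.

**5.5 Set-up.** Rigidity passes to closed subspaces. By (5.3) and Noetherian induction we may assume that

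- $Y$ is reduced and $Y_U$ is dense,
- $f_*\mathcal O_{Y_0}=\mathcal O_W$, and
- every nowhere dense closed subspace of $Y$ has a contraction.

Write $t$ for a local equation of $T$, and $Y_n=(t^n=0)$ for $n\geq 1$. By (2.2), $f$ extends to proper morphisms $f_n:Y_n\to W_n$, where $W\to W_n$ is a finite universal homeomorphism. We identify the étale sites of $W$ and $W_n$.

By Chow's lemma there is a proper birational morphism $\pi:P\to Y$, with $P$ reduced and carrying a line bundle $H$ that is ample over $S$. Let $B\supset Y_0$ be a nowhere dense closed subset of $Y$ outside which $\pi$ is an isomorphism. Let $\mathfrak b$ be its ideal, and set
$$\mathcal E=\pi_*H^{-1},\qquad \mathcal F=\mathfrak b\,\mathcal E.$$
These sheaves have no $t$-torsion.

Let $\mathcal F_n\subset\mathcal F$ be the preimage of the image of
$$f_n^*f_{n*}(\mathcal F/t^n\mathcal F)\to\mathcal F/t^n\mathcal F.$$
Then $t\mathcal F_n\subset\mathcal F_{n+1}\subset\mathcal F_n$. So the closed subsets of $Y_0$ where $t^{n-1}\mathcal F\not\subset\mathcal F_n$ decrease with $n$. Let $\Sigma$ be their stable value.

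**5.6 Claim.** *$Y\setminus f^{-1}f(\Sigma)$ has a contraction, with respect to $W\setminus f(\Sigma)$.*

*Proof.* We may assume that $\Sigma=\emptyset$. Choose $n$ with $t^{n-1}\mathcal F\subset\mathcal F_n$. Then $\mathcal F_n/t\mathcal F_n$ is a quotient of $\mathcal F_n/t^n\mathcal F$, so it is generated by sections locally over $W$.

Write the image of $\pi^*\mathcal F_n\to H^{-1}$ as $J\otimes H^{-1}$. The zero set of the ideal $J$ is $\pi^{-1}(B)$. Let $P'$ be the blow-up of $J$, with exceptional divisor $\Delta$ and projection $\pi':P'\to Y$. On $P'_0$ the bundle $\mathcal O(-\Delta)$ is ample over $W$. Indeed, locally over $W$ the sections embed $P'_0$ in $P_0\times\mathbb P^e$, and $\mathcal O(-\Delta)$ becomes $H\boxtimes\mathcal O(1)$.

Let $B_r\subset Y$ be the scheme theoretic image of $r\Delta$, and $B_r\to B_r^c$ a contraction. The Stein factorization of $\Delta\to B_r^c$ does not depend on $r$. Ampleness is an open condition. So, after removing from $Y$ a closed set disjoint from $Y_T$, we may assume that $\mathcal O_\Delta(-\Delta)$ is ample over $B_r^c$. This removal is harmless by (5.3). For $r\gg0$, (5.2) applies to $r\Delta\to B_r^c$ and gives $P'\to Z$.

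For $r\gg0$ we also have $\pi'_*\mathcal O(-r\Delta)\subset\mathcal O_Y$. This follows from the Artin–Rees lemma for proper morphisms [EGA, III.3.3.2], since a power of $\mathfrak b$ kills $\pi'_*\mathcal O_{P'}/\mathcal O_Y$. Hence
$$\mathcal O_Y=\pi'_*\mathcal O_{P'}\times_{\pi'_*\mathcal O_{r\Delta}}\mathcal O_{B_r}.\tag{5.6.1}$$

Let $\Gamma$ be the scheme theoretic image of $P'\amalg B_r$ in $Y\times Z$. It is proper and geometrically bijective over $Y$. Its structure sheaf embeds in the right side of (5.6.1), so $\Gamma\cong Y$. In the same way, (5.2.1) gives $\Gamma_U\cong Z_U$. The resulting morphism $Y\to Z$ is a contraction. ∎

It remains to prove that $\Sigma=\emptyset$. Suppose not, and let $w$ be a generic point of $f(\Sigma)$. Choose an affine étale neighborhood of $w$ over an open subset of $S$ where $T=(t=0)$. Lift it to each $W_n$, localize at $w$, and pull back to $Y_n$. We obtain the truncations of a Noetherian $t$-adic formal space $\mathfrak Y$, flat over $Y$.

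From now on all sheaves are pulled back to $\mathfrak Y$. The rings $R_n=H^0(\mathfrak Y,\mathcal O/t^n)$ are Noetherian and local, and the maps $R_{n+1}\to R_n$ are finite. This holds because the $f_n$ are proper with geometrically connected fibers.

**5.7 Claim.** *For fixed $k$, the subsheaves $\mathcal F_n+t^k\mathcal F$ on $\mathfrak Y$ are independent of $n\gg0$.*

*Proof.* Let $\kappa_n$ be the residue field of $R_n$. For an $R_n$-module $M$ put
$$\ell(M)=\operatorname{length}_{R_n}(M)/[\kappa_1:\kappa_n].$$
This number does not change if $M$ is viewed as an $R_{n+1}$-module.

Set $M_n=H^0(\mathcal F/t^n)$. Let $L_n$ be the image of the boundary map $\delta_n:M_n\to H^1(\mathcal F/t)$ of the sequence
$$0\to\mathcal F/t\xrightarrow{t^n}\mathcal F/t^{n+1}\to\mathcal F/t^n\to0.$$
Let $L^c$ be the image of $H^1(\mathcal F/t^{c+1})\to H^1(\mathcal F/t)$. The $L_n$ increase with $n$, and $L_n\subset L^c$ for all $n$ and $c$.

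Let $g$ be the contraction from (5.6). Choose $c\geq1$ such that $t^c$ kills $R^1g_*\mathcal F$, $R^2g_*\mathcal F$ and the cokernel of $g^*g_*\mathcal F\to\mathcal F$. Every nonclosed point of $\operatorname{Spec}R_{c+1}$ lies over $W\setminus f(\Sigma)$. At such a point, a class in $L^c$ has boundary in $t^cR^2g_*\mathcal F=0$. So it lifts to $R^1g_*\mathcal F$. Since $t^c$ kills the lift, the class lies in $L_c$. Therefore
$$\lambda:=\ell(L^c/L_c)<\infty.$$

Let $M_{n,k}$ be the image of $M_n\to M_k$. The kernel of this map is $t^kM_{n-k}$, and $\delta_n\circ t^k=\delta_{n-k}$. The kernel of $\delta_n$ is the image of $M_{n+1}$. Thus
$$M_{n,k}/M_{n+1,k}\cong L_n/L_{n-k}.$$
Summing gives $\ell(M_{c+k,k}/M_{n,k})\le k\lambda$ for all $n\ge c+k$.

So the $R_{c+k}$-submodules of $M_{c+k,k}$ generated by the $M_{n,k}$ form a decreasing chain of bounded colength. Such a chain stabilizes. Finally, $M_{n,k}$ generates the sheaf $(\mathcal F_n+t^k\mathcal F)/t^k\mathcal F$. ∎

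**5.8 End of the proof of (5.4).** By (5.7), the sheaves $\mathcal F/(\mathcal F_n+t^k\mathcal F)$ with $n\gg k$ are the truncations of a coherent quotient $\mathcal Q=\mathcal F/\mathcal G$ on $\mathfrak Y$. It has the following properties.

(5.8.1) $H^0(\mathcal G)=H^0(\mathcal F)$, since a global section of $\mathcal F$ lies in every $\mathcal F_n$.

(5.8.2) $\mathcal G/t\mathcal G$ is generated by global sections. Indeed, $\mathcal G/(\mathcal G\cap t^k\mathcal F)$ is, and $\mathcal G\cap t^k\mathcal F\subset t\mathcal G$ for $k\gg0$ by Artin–Rees.

(5.8.3) $t^c\mathcal Q$ is supported on the fiber over $w$, by the choice of $c$. No power of $t$ kills $\mathcal Q$, because $\mathcal G\subset\mathcal F_n$ for all $n$ and $\Sigma$ meets that fiber.

For $m\gg0$ the sheaf $\mathcal Q'=t^m\mathcal Q$ is nonzero and has no $t$-torsion. Let $\mathfrak a$ be its annihilator. The connected components of $\mathfrak A=V(\mathfrak a)$ are test spaces whose reductions are closed in the fiber over $w$. By rigidity these reductions are points, so $\mathfrak A$ is affine.

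Thus $H^0(\mathcal Q')$ is nonzero and has no $t$-torsion. By (5.8.1) it injects into $H^1(\mathcal G)$. We reach a contradiction by showing that a power of $t$ kills $H^1(\mathcal G)$. This step is modeled on the Zariski–Fujita theorem on finite base loci [Fujita83].

Let $\mathfrak P=P\times_Y\mathfrak Y$, and write the image of $\pi^*\mathcal G\to H^{-1}$ as $J\otimes H^{-1}$. By (5.8.2), $J/tJ$ is a quotient of a direct sum of copies of $H$. Hence $\mathcal O(1)$ is ample on $\operatorname{Proj}\bigoplus_rJ^r/tJ^r$. Serre vanishing gives
$$H^1\big((J^r/tJ^r)\otimes H^{-1}\big)=0\qquad(r\gg0).$$
Since $J^r$ has no $t$-torsion, it follows that $H^1(\mathfrak P,J^r\otimes H^{-1})=0$. By the Leray spectral sequence, $\mathcal G_r:=\pi_*(J^r\otimes H^{-1})$ has $H^1(\mathfrak Y,\mathcal G_r)=0$.

Now work on $\operatorname{Spec}R$, for an affine chart $\operatorname{Spf}R$ of $\mathfrak Y$. Outside $V(\mathfrak b)$, $t$ is invertible, $\pi$ is an isomorphism and $\mathcal E/\mathcal G=\mathcal Q'$. Also $J\subset\mathfrak b\mathcal O$. So $\mathcal E/\mathcal G$ is supported in $V(\mathfrak{ab})$, and $V(J)=\pi^{-1}V(\mathfrak{ab})$. By Artin–Rees for $\pi$, we get $\mathcal G_r\subset\mathcal G$ for $r\gg0$, and a power of $\mathfrak{ab}$ kills $\mathcal G/\mathcal G_r$.

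Thus $\mathcal G/\mathcal G_r$ has a finite filtration with coherent quotients, each killed by $\mathfrak a$ or by $\mathfrak b$. Those killed by $\mathfrak a$ have no $H^1$, since $\mathfrak A$ is affine. The others are sheaves on $B\times_Y\mathfrak Y$. As $B$ has a contraction, this is the completion of a proper algebraic space over a $t$-adically complete Noetherian ring, whose structure map is an isomorphism where $t\ne0$. By the existence theorem, $H^1$ of any coherent sheaf on it is killed by a power of $t$.

So a power of $t$ kills $H^1(\mathcal G)$. This contradiction proves (5.4), and with it (1.7). ∎

## 6. Construction of Quotients

We now prove the remaining results stated in the introduction.

**6.1 Proof of (1.4.1) ⇒ (1.4.2) ⇒ (1.4.3).** Quotients are stable under base change. Over a Noetherian base, specializations lift along the quotient map $q$. So
$$G\cdot\overline{Gx}=q^{-1}\big(\overline{q(x)}\big),$$
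which is closed. This proves (1.4.2).

Assume (1.4.2). The set $R$ is constructible and becomes closed over every complete DVR. Hence it is stable under specialization, and so closed. The quotient of $X_V$ carries a full and finite family, so the action is rigid by (4.4). ∎

**6.2 Proof of (1.4.3) ⇒ (1.4.1).** The hypotheses pass to subschemes of $S$. By Noetherian induction we may assume that a quotient exists over every proper closed subscheme of $S$.

If $S_{\mathbb Q}\ne\emptyset$, the quotient over $S_{\mathbb Q}$ spreads out to some $U=S[1/N]$; for universal submersiveness, see [Rydh10, §6]. If $S_{\mathbb Q}=\emptyset$, choose a nonempty open $U$ on which some prime is nilpotent and $\dim G_s$ is constant. Then a quotient exists over $U$ by (3.4).

In both cases $S\setminus U$ is a finite disjoint union of closed sets, each of a single positive characteristic. We add these to $U$ one at a time. So assume that $T=S\setminus U$ has characteristic $p$, and that we have quotients $X_U\to Z_U$ and $X_T\to W$.

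Let $S'\to S$ be the blow-up of $T$, with exceptional divisor $T'$. Take $Y$ as in (3.6). After blowing up $Y_T$, we may assume that $Y$ lies over $S'$.

The matching locus in $Y_0\times W$ is proper over $W$, and maps to $Y_0$ by a finite universal homeomorphism. By (2.2), after replacing $W$ by another quotient of $X_T$, we obtain a proper morphism $f:Y_0\to W$. It sends a point to the orbit that it parametrizes. Let $f':Y_0\to W\times T'$ be the induced morphism.

We claim that $(Y,f')$ is rigid over $S'$. Take $u:\mathfrak A\to Y$ as in (5.1.3), with $f'\circ u$ constant on $A$. By (4.2) we may assume that $\mathfrak A$ is normal. Then $\mathfrak A\to S'$ factors through the complete DVR $\Lambda=H^0(\mathfrak A,\mathcal O)$, whose generic point maps to $U$. In the family over $Y\times_{S'}\operatorname{Spec}\Lambda$, every orbit of the generic fiber occurs once. This family is constant on $A$. Since the action is rigid, $u$ is constant on $A$, as claimed.

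By (5.4) and (5.3), $(Y,f')$ is negative, say with respect to the ideal $I$. As $\mathcal O(-T')$ is ample over $S$, the ideal $I\cdot\mathcal O(-mT')$ with $m\gg0$ shows that $(Y,f)$ is negative. By (5.3), $(Y,f)$ has a contraction $Y\to Z$.

The complete families on $Y$ and $W$ descend along the proper surjection $Y\amalg W\to Z$. In the resulting family every orbit occurs exactly once, and over $U$ it is the graph of the given quotient. By (2.5), $X$ has a quotient. ∎

For proper actions, rigidity can be tested on an explicit family.

**6.3 Proposition.** *Assume that $G$ has affine fibers, and that the action is proper and has closed saturations. For a complete DVR $V$ over $S$, let $H\subset G_V$ be the scheme theoretic closure of the generic fiber. Let $P_V\subset X_V/H$ be the closure of the generic fiber. Then $P_V$ carries a complete family of $G$-orbits, and the action is rigid iff all these families are rigid.*

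*Proof.* Write $G_0$, $H_0$, $X_0$ for the special fibers. The groups $H/V$ and $G_0$ are flat and act properly with finite stabilizers. So $X_V/H$ and $X_0/G_0$ exist by [Keel-Mori97].

The map $X_V\to X_V/H$ is open, so the preimage of $P_V$ is the closure of the generic fiber of $X_V$. Let $C$ be the graph of the map from this preimage to $P_V$. For a compactification $\bar P_V$, the graph is closed in $\bar P_V\times X_V$. It is the union of the sets $\overline{Gx}$, where $x$ runs through its generic points. By (1.3.2), $G\cdot C$ is closed in $\bar P_V\times X_V$. So it is a complete family over $P_V$, in which each orbit of the generic fiber occurs once.

Adding the finite family over $X_0/G_0$ makes it full. Now apply (4.4). ∎

**6.4 Proof of (1.5).** By (1.4), we only need to show that a closed action with closed saturations is rigid. In case (1.5.1), there is a full and finite family by (3.3) and (3.4). Its base change to any $V$ is full and finite, so (4.4) applies.

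In case (1.5.2), we show that the family over $P_V$ in (6.3) is finite. Let $x$ be a geometric point of $X_0$. The points of $P_V$ that parametrize $G_0x$ form a proper space, since the family is complete. This space lies in the image of
$$H_0\backslash G_0\to (X_V/H)_0,\qquad g\mapsto gx,$$
which is a proper morphism because the action is proper. Homogeneous spaces of connected solvable affine groups are affine, so $H_0\backslash G_0$ is affine. The preimage of our space is thus proper and affine, hence finite. ∎

**6.5 Proof of (1.6).** By [Keel-Mori97], a proper action has a quotient over $S_{\mathbb Q}$. By (1.5.1), it suffices to show that $\dim G_s$ is locally constant and that the action has closed saturations.

In case (1.6.1), $\dim G_s=\dim H_s$. This is locally constant because $H$ is universally open. For the same reason $\overline{Gx}$ is $H$-invariant. So $G\cdot\overline{Gx}=E\cdot\overline{Gx}$, which is closed since $E$ is finite.

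In case (1.6.2), necessity holds because the translation action is proper. Conversely, let $Q$ be a quotient of $GL_{n,S}$ by left translations. Over a DVR, $Q$ is irreducible and both of its fibers are nonempty, so they have the same dimension. Hence $\dim G_s$ is locally constant.

The set $G\cdot\overline{Gx}$ is constructible, so we must show that it is stable under specialization. Let $y$ be one of its points and $z$ a specialization of $y$. There are

- a valuation ring $V_1$ with algebraically closed residue field $k$,
- a valuation ring $V_2$ with fraction field $k$, and
- points $a\in X_T(V_1)$, $b\in X_T(V_2)$ and $g\in G(k)$,

such that the generic point of $a$ lies in $Gx$, the point $b$ realizes $y\rightsquigarrow z$, and $b=ga$ over $k$. Set $V=V_1\times_kV_2$. A $V_1$-point and a $V_2$-point of a space that agree over $k$ glue to a $V$-point, by the valuative criterion applied to a compactification.

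Lift $g^{-1}$ to $\gamma\in GL_n(V_1)$. The images of $\gamma$ and of $1\in GL_n(V_2)$ glue to a point of $Q(V)$. After extending $V$, and $V_1,V_2$ with it, this point lifts to $c\in GL_n(V)$. Then
$$h:=c\gamma^{-1}\in G(V_1),\qquad e:=c|_{V_2}\in G(V_2),$$
and $h=eg$ over $k$. So $ha$ and $eb$ glue to a $V$-point of $X_T$, with generic point in $Gx$ and closed point in $Gz$. Thus $z\in G\cdot\overline{Gx}$. ∎

## 7. Examples

The three actions below are free and proper. Each violates exactly one of the conditions in (1.4.3).

**7.1 Example.** Let $S=\mathbb A^2$ over a field of characteristic $p$. Let $S^*=S\setminus0$, and let $L^*\subset S^*$ be a punctured line through the origin. The subgroup scheme $G=S\amalg L^*$ of $(\mathbb Z/2)_S$ acts on $X=S\amalg S^*$ by exchanging the two copies of $L^*$.

If $x$ is the generic point of the second component, then $G\cdot\overline{Gx}=L^*\amalg S^*$, which is not closed. So there is no quotient. Over any complete DVR, $G$ is the union of a flat subgroup and its finite special fiber. There a quotient exists by (1.6.1), so the action is rigid by (4.4).

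**7.2 Example.** Let $S=\operatorname{Spec}\mathbb Z_p$, and let $G\subset GL_2$ be defined by $p\,g_{21}=0$. This is the union of a Borel subgroup $H$ with the special fiber of $GL_2$. Let it act on $X=GL_2$.

Each $\overline{Gx}$ is $H$-invariant and $GL_2/H$ is proper, so the action has closed saturations. The family of (6.3) is parametrized by $\mathbb P^1_S$ and is constant on the special fiber. The formal completion of $\mathbb P^1_S$ is a test space, so the action is not rigid.

**7.3 Example.** This example realizes by a group action the obstruction found in [Holmann63, p. 342].

Let $S=\mathbb A^2_{\mathbb C}$ and $\Phi=(\mathbb Z/2)^3$. Choose seven distinct lines $L_\tau$ through the origin, indexed by $0\ne\tau\in\Phi$. Then $G=S\amalg\coprod L_\tau$ is a finite reduced subgroup scheme of $\Phi_S$.

For $\alpha\ne\beta$ in $\Phi$, choose linear forms $\lambda_{\alpha\beta}=-\lambda_{\beta\alpha}$ on $L_{\alpha+\beta}$. Such systems form a vector space of dimension 28. Those of the form $(\ell_\alpha-\ell_\beta)|_{L_{\alpha+\beta}}$, with $\ell_\alpha$ linear on $S$, form a subspace of dimension at most 16. Take $\lambda$ outside this subspace.

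Let $G$ act on $X=\Phi\times S\times\mathbb A^1$ by
$$\tau\cdot(\alpha,s,z)=\big(\alpha+\tau,\ s,\ z+\lambda_{\alpha,\alpha+\tau}(s)\big)\qquad(s\in L_\tau).$$
This is an action because distinct lines meet in the reduced origin, where all the $\lambda_{\alpha\beta}$ vanish. As $G$ is finite, the action is closed and has closed saturations. It is rigid because $X$ itself carries a full and finite family.

Let $(f_\alpha)$ be an invariant function. Expand it in $s$ as
$$f_\alpha=f(z)+\ell_\alpha(s;z)+\cdots,$$
where $\ell_\alpha$ is linear in $s$. Invariance to first order gives
$$(\ell_\alpha-\ell_\beta)|_{L_{\alpha+\beta}}=f'(z)\,\lambda_{\alpha\beta}.$$
By the choice of $\lambda$ we get $f'=0$. So invariant functions do not separate the orbits over the origin.

A quotient map would be finite, so its target would be affine by Chevalley's theorem, and invariant functions would separate the orbits. Hence there is no quotient.
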